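\documentclass[a4paper,11pt]{article}

\usepackage{geometry}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\spin}{\mathfrak{spin}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
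\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Span}{Span}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\newcommand{\hx}{\hat{x}}

\title{On the order of differentiation in Singer's homogeneity theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Pecastaing showed that a Cartan geometry modeled on $G/P$ is locally homogeneous as soon as it is infinitesimally homogeneous of order $\dim P$. For the classical structures this order is quadratic in the dimension $n$ of the manifold. We replace it by an order which is never larger, and which is linear in $n$ for all reductive and all parabolic geometries. For metrics of any signature we get $2n-3$. The order at which Killing generators become integrable is lowered in the same way. For Riemannian metrics we determine the optimal order in Singer's theorem: it is $n-3$ if $n\geq 5$, and $2$ if $n=4$.
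\end{abstract}

\tableofcontents

\section{Introduction}

A geometric structure whose curvature looks the same at all points, together with sufficiently many of its derivatives, is locally homogeneous. This article asks how many derivatives are needed. We find the order of magnitude for metrics of any signature and for linear connections, and the exact answer for Riemannian metrics.

\subsection{From Singer's theorem to Cartan geometries}

A pseudo-Riemannian manifold is \textit{$k$-curvature homogeneous} if any two of its tangent spaces are related by a linear isometry preserving $R,\nabla R,\ldots,\nabla^kR$. Singer (\cite{singer}) proved that a Riemannian $n$-manifold which is $\frac{n(n-1)}{2}$-curvature homogeneous is locally homogeneous, and Podest\`a and Spiro (\cite{podesta}) treated the other signatures. The least order that forces local homogeneity in signature $(p,q)$ is denoted by $k_{p,q}$.

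The corresponding notion for Cartan geometries is $k$-infinitesimal homogeneity, recalled in Section \ref{s:background}. Our starting point is the following result of Pecastaing.

\begin{thm*}[\cite{pecastaing}, Theorem 1]
On a connected manifold, every $(\dim P)$-infinitesimally homogeneous Cartan geometry with model $G/P$ is locally homogeneous.
\end{thm*}

The proof rests on Singer's observation that, for a geometry which is not locally homogeneous, the stabilizers of the successive derivatives of the curvature form a strictly decreasing chain in $\p$. Since $\mathfrak{gl}_n(\R)$ and $\so(p,p)$ contain chains of subalgebras of quadratic length, this observation alone cannot give better than a quadratic bound. On the other side, Gilkey and Nik\v{c}evi\'c gave examples with a linear number of derivatives, from which $k_{p,q}\geq\min(p,q)$ (\cite{gn1}, \cite{gn2}). Milson and Pelavas proved $k_{1,3}=3$ (\cite{milson}).

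We show that the true growth is linear. Let $\X=G/P$, and let $\cV=\Hom(\Lambda^2(\g/\p),\g)$ be the space where the curvature takes its values. Define
\begin{equation*}
\nu(\X)=\min_{\n,\,\mathcal{B}}\ \max_{X\in\n,\ \alpha\in\mathcal{B}}\ \dim P\cdot(X,\alpha),
\end{equation*}
where $\n$ runs over the vector space complements of $\p$ in $\g$, and $\mathcal{B}$ over the subsets spanning $\cV^*$. Clearly $\nu(\X)\leq\dim P$.

\begin{thm}
\label{thm:linear}
Let $(M,\mathcal{C})$ be a Cartan geometry with model $\X$, where $M$ is connected of dimension $n\geq2$. Put $\nu=\nu(\X)$.
\begin{enumerate}
\item If the geometry is $\nu$-infinitesimally homogeneous, it is locally homogeneous.
\item One has $\nu\leq 5n$ if $\X$ is reductive, and $\nu\leq 6n$ if $\X$ is parabolic.
\item In the first assertion one may take $\nu=2n-3$ for pseudo-Riemannian metrics, and $\nu=3n-2$ for torsion-free connections.
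\item If $n\geq4$, the order $n-4$ is not sufficient, either for metrics of any given signature or for torsion-free connections.
\end{enumerate}
\end{thm}

In particular
\begin{equation*}
n-3\leq k_{p,q}\leq 2n-3, \qquad n=p+q.
\end{equation*}
Some hypothesis on the model is necessary for a bound in terms of $n$. Indeed, there are models of dimension $3$, with $\dim P$ arbitrarily large, for which the order $\dim P$ is optimal (Section \ref{ss:jets}).

\subsection{Killing generators}

A Killing generator of order $r$ is a direction in the Cartan bundle along which the curvature and its first $r-1$ derivatives are stationary. After work of Nomizu (\cite{nomizu}) and Melnick (\cite{melnick}), Pecastaing proved that generators of order $\dim G+1$ come from local Killing fields over an open dense set (\cite{pecastaing}, Theorem 2). This order can also be made linear.

\begin{thm}
\label{thm:killing}
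Let $(M,\mathcal{C})$ be a Cartan geometry of dimension $n\geq 2$, and let $\nu$ be as in assertion 1 or 3 of Theorem \ref{thm:linear}. Over an open dense subset of $M$, every Killing generator of order $n+\nu$ comes from a local Killing field.

For metrics this order is $3n-3$. If $p,q\geq2$ and $n=p+q\geq5$, it cannot be lowered below $3n-12$ in signature $(p,q)$.
\end{thm}

\subsection{The Riemannian case}

In definite signature, chains of subalgebras are short, and linear upper bounds were known. Gromov gave $\frac32n-1$ (\cite{gromov}), and the maximal length of a chain of connected subgroups of $SO(n)$, computed in \cite{bls}, yields about $\frac54n$. Meusers (\cite{meusers}) found homogeneous spaces whose chain of stabilizers is arbitrarily long. However, to our knowledge, no $1$-curvature homogeneous Riemannian manifold was known other than the locally homogeneous ones, and it has been conjectured that there is none (see \cite{dunn}, Section 1.1). One has $k_{0,2}=0$ and $k_{0,3}=1$ (\textit{loc.\ cit.}). We settle all the other dimensions.

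\begin{thm}
\label{thm:riemannian}
One has $k_{0,n}=n-3$ for every $n\geq5$, and $k_{0,4}=2$.
\end{thm}

The conjecture is therefore false in every dimension $n\geq4$. Note that the value $k_{0,4}=2$ contradicts the value $1$ which \cite{gn2} and \cite{dunn} quote from Sekigawa, Suga and Vanhecke (\cite{ssv1}, \cite{ssv2}). For this reason our four-dimensional example is given in coordinates, with all its connection forms, in Section \ref{ss:four}.

In indefinite signature and for connections we do not determine the exact optimal order. Theorem \ref{thm:linear} gives it asymptotically within a factor $2$ and $3$ respectively.

\subsection{Organization of the paper}

Section \ref{s:background} attaches to a Cartan geometry a sequence of spaces of polynomials, stable under differentiation. The upper bounds of Theorems \ref{thm:linear} and \ref{thm:killing} are deduced from this stability in Section \ref{s:linear}. Section \ref{s:riemannian} proves the upper bounds of Theorem \ref{thm:riemannian}. All the lower bounds come from the examples of Section \ref{s:examples}. Two lemmas on compact Lie algebras are proved in the appendix.

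\subsection*{Conventions and notations}

Manifolds are smooth and connected, and $n=\dim M$. We assume that $\p$ contains no non-zero ideal of $\g$. The derived algebra of a Lie algebra $\s$ is written $\s'$. A dot denotes the natural action on tensors, and $\iota_X$ the insertion of $X$ as first argument. In computations with moving frames we omit the sign $\wedge$.

\section{Geometric background: symbols of the curvature}
\label{s:background}

We follow the notations of \cite{pecastaing}. A Cartan geometry $(M,\mathcal{C})$ consists of a principal $P$-bundle $\hat M\to M$ and a Cartan connection $\omega:T\hat M\to\g$. For $X\in\g$, put $\tilde X=\omega^{-1}(X)$. The curvature map $K:\hat M\to\cV$ is given by
\begin{equation}
\label{eq:bracket}
\omega([\tilde X,\tilde Y])=[X,Y]-K(X,Y).
\end{equation}
Its derivatives are $D^jK(X_1,\ldots,X_j)=\tilde X_1\cdots\tilde X_jK$, and we set $\cD^jK=(K,\ldots,D^jK)$. These maps are $P$-equivariant, so that
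\begin{equation}
\label{eq:vertical}
\tilde A\,D^jK=-A\cdot D^jK\qquad(A\in\p).
\end{equation}
The geometry is \textit{$k$-infinitesimally homogeneous} if the image of $\cD^kK$ is one $P$-orbit. For a metric or a torsion-free connection, $\g=\p\ltimes V$ with $V=\R^n$, and the restriction of $D^jK$ to $V$ is $\nabla^jR$. By (\ref{eq:bracket}) and (\ref{eq:vertical}), $\cD^kK$ is then an equivariant linear function of $(R,\ldots,\nabla^kR)$, and we recover curvature homogeneity.

\subsection{Symbols}

At a point $\hx\in\hat M$, put $\h_{-1}=\g$ and
\begin{equation*}
\h_j=\{A\in\g\ :\ (\tilde A\,\cD^jK)(\hx)=0\},\qquad \s_j=\h_j\cap\p.
\end{equation*}
Thus $\h_{r-1}$ is the space of \textit{Killing generators of order $r$}, and $\s_j$ is the stabilizer of $\cD^jK(\hx)$ in $\p$.

\begin{dfn}
The \textit{symbol} of $A\in\h_{j-1}$ is $\sigma_j(A)=(\tilde A\,D^jK)(\hx)$. We write $E_j=\sigma_j(\h_{j-1})$, so that $E_j\simeq\h_{j-1}/\h_j$.
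\end{dfn}

The next lemma is the form taken here by the usual prolongation property of the symbols of a differential system.

\begin{lem}
\label{lem:symbol}
One has $E_j\subset S^j(\g/\p)^*\otimes\cV$. If $j\geq1$ and $\dim\h_{j-1}$ is constant near $\hx$, then $\iota_XE_j\subset E_{j-1}$ for all $X\in\g$.
\end{lem}

\begin{proof}
Let $A\in\h_{j-1}$. By (\ref{eq:bracket}), exchanging two adjacent arguments changes $D^jK$ by a polynomial in $\cD^{j-1}K$. By (\ref{eq:vertical}), $\iota_BD^jK$ is also such a polynomial when $B\in\p$. These polynomials are killed by $\tilde A$ at $\hx$, which proves the first assertion.

For the second, extend $\tilde A_{\hx}$ to a local vector field $\mathbf A$ with $\mathbf A\,\cD^{j-1}K=0$. Then
\begin{equation}
\label{eq:shift}
[\mathbf A,\tilde X]\,D^iK=\iota_X(\mathbf A\,D^{i+1}K)\qquad(0\leq i\leq j-1).
\end{equation}
Hence $B=\omega([\mathbf A,\tilde X]_{\hx})$ lies in $\h_{j-2}$, and $\sigma_{j-1}(B)=\iota_X\sigma_j(A)$.
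\end{proof}

\subsection{Symbols and local Killing fields}

The following integrability criterion is known (\cite{nomizu}; \cite{pecastaing}, Section 4). We include a short proof.

\begin{lem}
\label{lem:integration}
Let $r\geq0$. Suppose that, on an open subset of $\hat M$, $\dim\h_r$ is constant and $E_{r+1}=0$. Then, on this subset, every element of $\h_r$ comes from a local Killing field.
\end{lem}

\begin{proof}
Consider the linear connection on $T\hat M$ whose derivative along $\tilde X$ is $\mathbf A\mapsto[\tilde X,\mathbf A]$. Since $\h_r=\h_{r+1}$, formula (\ref{eq:shift}) shows that it preserves the subbundle $\omega^{-1}(\h_r)$. Write $[\tilde X,\tilde Y]=\sum c_i\tilde Z_i$, with $(Z_i)$ a basis of $\g$. The curvature of the connection, evaluated on $(\tilde X,\tilde Y)$, sends $\mathbf A$ to $-\sum(\mathbf Ac_i)\tilde Z_i$. This is zero on the subbundle, by (\ref{eq:bracket}). So every vector of the subbundle extends to a local parallel section, that is, to a vector field preserving $\omega$. Such a field is locally the lift of a Killing field (\cite{pecastaing}, Section 2.2).
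\end{proof}

\begin{prop}
\label{prop:chain}
Suppose that $(M,\mathcal{C})$ is $k$-infinitesimally homogeneous and not locally homogeneous. Then there is a point $\hx$ at which:
\begin{enumerate}
\item $E_0,\ldots,E_{k+1}$ are non-zero, and $\iota_XE_j\subset E_{j-1}$ for $1\leq j\leq k+1$;
\item for $j\leq k$, the $\s_j$-module $E_j$ equals $\s_{j-1}\cdot D^jK$ and is isomorphic to $\s_{j-1}/\s_j$.
\end{enumerate}
In particular $\p\supsetneq\s_0\supsetneq\cdots\supsetneq\s_k$.
\end{prop}

\begin{proof}
For $j\leq k$ the map $\cD^jK$ takes its values in one orbit, so the image of its differential is $\p\cdot\cD^jK$. Hence $\dim\h_j$ is constant and $\h_j+\p=\g$. It follows that $\h_{j-1}=\h_j+\s_{j-1}$, which gives 2 at every point. If $E_{k+1}$ vanished everywhere, local Killing fields would span each tangent space of $M$ by Lemma \ref{lem:integration}, and the geometry would be locally homogeneous. At a point where $E_{k+1}\neq0$, Lemma \ref{lem:symbol} gives 1.
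\end{proof}

\section{Linear bounds for Cartan geometries}
\label{s:linear}

The idea is that all the steps of the chain $(\h_j)$ can be detected by a single component of the curvature, differentiated in a single direction. Only a small part of $\p$ moves this component and this direction.

\subsection{Test sets}

\begin{dfn}
A subset $\mathcal T\subset\g\times\cV^*$ is a \textit{test set} for $(M,\mathcal{C})$ if, for every non-zero symbol $e$, at any point and of any degree, there is $(X,\alpha)\in\mathcal T$ with $\alpha(e(X,\ldots,X))\neq0$. Its \textit{width} is the largest dimension of the $P$-orbit of one of its elements.
\end{dfn}

\begin{prop}
\label{prop:test}
Suppose that $(M,\mathcal{C})$ has a test set of width at most $\nu$. Then $\nu$-infinitesimal homogeneity implies local homogeneity. Without any homogeneity assumption, Killing generators of order $n+\nu$ come from local Killing fields over an open dense set.
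\end{prop}

\begin{proof}
Let $\hx$ be a point near which $\h_0,\ldots,\h_{r-1}$ have constant dimension, and suppose that $E_r$ contains some $e\neq0$. Choose $(X,\alpha)$ in the test set with $\alpha(e(X,\ldots,X))\neq0$. Let $\z\subset\p$ be the stabilizer of $(X,\alpha)$. Consider the linear forms
\begin{equation*}
\ell_i(A)=\big(\tilde A\,\tilde X^i\alpha(K)\big)(\hx),\qquad A\in\g,\quad 0\leq i\leq r.
\end{equation*}
If $A\in\z$, the field $\tilde A$ commutes with $\tilde X$ and kills the function $\alpha(K)$. So all the $\ell_i$ vanish on $\z$.

By Lemma \ref{lem:symbol}, for each $j\leq r$ there is $A_j\in\h_{j-1}$ with $\sigma_j(A_j)=(\iota_X)^{r-j}e$. Then $\ell_i(A_j)=0$ for $i<j$, whereas $\ell_j(A_j)=\alpha(e(X,\ldots,X))\neq0$. Therefore
\begin{equation}
\label{eq:independent}
A_0,\ldots,A_r\ \text{ are linearly independent modulo }\z.
\end{equation}

Suppose that the geometry is $\nu$-infinitesimally homogeneous and not locally homogeneous. By Proposition \ref{prop:chain} we can take $r=\nu$, and choose all the $A_j$ in $\p$. Then (\ref{eq:independent}) contradicts $\dim\p/\z\leq\nu$.

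For the second assertion take $r=n+\nu$. The functions $\dim\h_j$ are $P$-invariant and upper semi-continuous, so $\dim\h_0,\ldots,\dim\h_{r-1}$ are locally constant over an open dense subset of $M$. Since $\dim\g/\z\leq r$, statement (\ref{eq:independent}) forces $E_r=0$ there. We conclude by applying Lemma \ref{lem:integration} to $\h_{r-1}$.
\end{proof}

Symbols are homogeneous polynomial maps $\g/\p\to\cV$. Hence each set $\n\times\mathcal B$ occurring in the definition of $\nu(\X)$ is a test set. This proves the first assertions of Theorems \ref{thm:linear} and \ref{thm:killing} with $\nu=\nu(\X)$.

\subsection{Reductive and parabolic models}

Suppose that $\g=\p\oplus\n$ with $[\p,\n]\subset\n$. The kernel of the action of $\p$ on $\n$ is an ideal of $\g$, hence zero. So $\cV^*$ is spanned by the forms
\begin{equation*}
K\mapsto\xi\big(K(Y_1,Y_2)_{\n}\big),\qquad K\mapsto\xi\big([K(Y_1,Y_2)_{\p},Y_3]\big),\qquad Y_i\in\n,\ \xi\in\n^*.
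\end{equation*}
If $\alpha$ is one of them and $X\in\n$, the stabilizer of $(X,\alpha)$ contains the elements of $\p$ killing $X,Y_1,Y_2,Y_3,\xi$. These are at most $5n$ linear conditions, so $\nu(\X)\leq5n$.

In the parabolic case, $\g=\g_-\oplus\g_0\oplus\p_+$ is semisimple and $\p=\g_0\oplus\p_+$. The $\g_0$-module $\p_+$ is dual to $\n=\g_-$, and $\g_0$ acts faithfully on $\n$ for the same reason as before. We use the forms above with $\g_0$ in place of $\p$, together with the forms pairing $K(Y_1,Y_2)_{\p_+}$ with $Y_3$. The stabilizer of $(X,\alpha)$ then contains a subspace of codimension at most $5n$ in $\g_0$. Hence $\nu(\X)\leq6n$.

\subsection{Metrics and torsion-free connections}

Here the Bianchi identities allow smaller test sets. The lemma below is the linear algebra behind the classical description of jets in normal coordinates. That description was used by Jentsch (\cite{jentsch}) to estimate the length of Singer's chain for certain homogeneous spaces.

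\begin{lem}
Let $e\in E_j$, viewed as a polynomial map $x\mapsto e_x$ from $V$ to the space of curvature tensors. For a torsion-free connection, if $e_x(x,y)y=0$ for all $x,y$, then $e=0$. For a metric, if $\langle e_x(x,y)y,x\rangle=0$ for all $x,y$, then $e=0$.
\end{lem}

\begin{proof}
Being a derivative of the function $\nabla^jR$, the symbol $e$ satisfies both Bianchi identities. In other words it is an $\End(V)$-valued $2$-form on $V$ with $\dd e=0$ and $e\wedge\dd x=0$. Put $\Gamma_x(y)=\frac1{j+2}e_x(x,y)$, so that $\dd\Gamma=e$ and $\Gamma_x(x)=0$. Contracting $e\wedge\dd x=0$ with the Euler field gives $e\,x=-(j+2)\,\Gamma\wedge\dd x$. Thus
\begin{equation*}
\dd(\Gamma x)=e\,x-\Gamma\wedge\dd x=-(j+3)\,\Gamma\wedge\dd x.
\end{equation*}
Consequently, if $\Gamma_x(y)x$ vanishes identically, then $\Gamma_x(y)z$ is symmetric in $y,z$.

In the first case $\Gamma_x(y)z$ is skew in $y,z$ by hypothesis. Then $\Gamma_x(y)x=-\Gamma_x(x)y=0$, so it is also symmetric, and $\Gamma=0$. In the second case the operator $y\mapsto\Gamma_x(y)x$ is self-adjoint, hence zero by hypothesis. So $\langle\Gamma_x(y)z,u\rangle$ is symmetric in $y,z$ and skew in $z,u$, and again $\Gamma=0$.
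\end{proof}

For metrics we obtain a test set parametrized equivariantly by the pairs $(x,y)\in V^2$. Such pairs have three independent invariants, their scalar products, so their orbits have dimension at most $2n-3$. For connections we use the forms $R\mapsto\xi(R(x,y)y)$. The triples $(x,y,\xi)\in V^2\times V^*$ have the invariants $\xi(x)$ and $\xi(y)$, so the width is at most $3n-2$. This completes the proof of the upper bounds in Theorems \ref{thm:linear} and \ref{thm:killing}.

\section{Singer's theorem for Riemannian metrics}
\label{s:riemannian}

We first show that, when $P$ is compact, each step of Singer's chain except the last must decrease the semisimple part. A chain of length $n-3$ then has to start from one of a few subalgebras of $\so(n)$, which we exclude in turn.

\subsection{Compact structure groups}

Assume that $P$ is compact, and place ourselves at a point given by Proposition \ref{prop:chain}.

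\begin{lem}
\label{lem:torus}
For $1\leq j\leq k-1$, the algebra $\s_{j-1}'$ is not contained in $\s_j$.
\end{lem}

\begin{proof}
Suppose that $\s_{j-1}'\subset\s_j$. Let $\mathfrak c$ be the center of $\s_{j-1}$ and $T=D^jK$. Then $E_j=\mathfrak c\cdot T$. Take $B\in\s_j$ and $\phi=B\cdot D^{j+1}K\in E_{j+1}$. For $X\in\g$, write $\iota_X\phi=A_X\cdot T$ with $A_X\in\mathfrak c$. This tensor is killed by $B$, so that
\begin{equation}
\label{eq:Bphi}
\iota_X(B\cdot\phi)=-\iota_{[B,X]}\phi .
\end{equation}
As $\phi$ and $B\cdot\phi$ are symmetric, we get $\phi([B,X],Y,\ldots)=\phi(X,[B,Y],\ldots)$. That is, $A_{[B,X]}\cdot T=B_1(A_X\cdot T)$, where $B_1$ composes the first argument of a tensor with $\mathrm{ad}\,B$.

For invariant scalar products, $A_{[B,X]}$, $B_1$ and $A_X$ are three commuting skew-symmetric operators. Their product is therefore skew-symmetric, and
\begin{equation*}
|A_{[B,X]}\cdot T|^2=-\langle T,A_{[B,X]}B_1A_X\,T\rangle=0 .
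\end{equation*}
By (\ref{eq:Bphi}), $B\cdot B\cdot D^{j+1}K=0$. Since $B$ is skew-symmetric, $B\cdot D^{j+1}K=0$. Thus $\s_j=\s_{j+1}$, a contradiction.
\end{proof}

To measure chains of semisimple algebras, define for a compact simple Lie algebra $\fa$
\begin{equation*}
w(\fa)=2\rk\fa-\epsilon(\fa),\qquad
\epsilon(\fa)=\begin{cases}2&\text{for }A_\ell\ (\ell\geq2)\text{ and }D_\ell\ (\ell\geq4),\\0&\text{for }F_4,\\1&\text{otherwise.}\end{cases}
\end{equation*}
Extend $w$ and $\epsilon$ additively to compact semisimple algebras. Note that $w(\so(d))=d-2$ for all $d\geq3$. The next two lemmas are proved in the appendix.

\begin{lem}
\label{lem:weight}
If $\fb\subsetneq\fa$ are compact semisimple, then $w(\fb)<w(\fa)$.
\end{lem}

\begin{lem}
\label{lem:list}
Let $n\geq5$, and let $\fa\subsetneq\so(n)$ be semisimple with $w(\fa)\geq n-4$. Up to conjugacy in $O(n)$, $\fa$ is one of the following:
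\begin{enumerate}
\item[(a)] $\su(m)$ with $n=2m\geq6$; $\g_2$ with $n=7$; $\spin(7)\subset\so(8)$ with $n=8$ or $9$; $\fsp(2)\oplus\fsp(1)$ with $n=8$;
\item[(b)] the standard $\so(n-1)$, or the standard $\so(d)\oplus\so(n-d)$ with $3\leq d\leq n-3$;
\item[(c)] the standard $\so(n-2)$;
\item[(d)] for $n=5$, $\su(2)$ acting on $\CC^2\oplus\R$, or $\so(3)$ acting irreducibly.
\end{enumerate}
\end{lem}

Lemmas \ref{lem:torus} and \ref{lem:weight} give
\begin{equation}
\label{eq:weight}
w(\s_j')\geq k-1-j\qquad(0\leq j\leq k-1).
\end{equation}
In particular, for every Cartan geometry with $P$ compact, infinitesimal homogeneity of order $2\rk\p'+2$ implies local homogeneity.

\subsection{Setting of the proof}

Let $n\geq5$ and $k=n-3$. Assume for contradiction that $M$ is a $k$-curvature homogeneous Riemannian $n$-manifold which is not locally homogeneous. By Proposition \ref{prop:chain} and Lemma \ref{lem:torus},
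\begin{equation}
\label{eq:standing}
\so(n)\supsetneq\s_0\supsetneq\s_1\supsetneq\s_2,\qquad\s_0'\not\subset\s_1,\qquad\nabla R\neq0,\qquad E_3\neq0 .
\end{equation}
By (\ref{eq:weight}), $\s_0'$ is in the list of Lemma \ref{lem:list}. Curvature homogeneous spaces with symmetries of types (a) to (c) were studied by Tsukada (\cite{tsukada}), and some of our computations overlap with that work. We do not rely on it.

Choose a local orthonormal frame $(e_I)$ in which $R$, $\nabla R$ and $\nabla^2R$ have constant components. Let $(\theta^I)$ be the dual coframe, and write
\begin{equation*}
\dd\theta^I=-\sum_L\omega_{IL}\theta^L,\qquad\Omega_{IJ}=\dd\omega_{IJ}+\sum_L\omega_{IL}\omega_{LJ}.
\end{equation*}
The covariant derivative of a tensor with constant components is given by the action of the matrix $(\omega_{IJ})$. Hence, for $j=0,1$, the class $\overline\omega_j\in V^*\otimes(\so(n)/\s_j)$ of this matrix is constant, and $\s_{j+1}$ is its stabilizer in $\s_j$.

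\subsection{Algebras acting transitively on a sphere}

We exclude case (a). Recall that $S^2\Lambda^2V$ is the direct sum of $\Lambda^4V$ and the space of curvature tensors.

For $\g_2$ on $\R^7$ and $\spin(7)$ on $\R^8$, the module $\Lambda^2$ has two inequivalent irreducible summands, and there is an invariant $4$-form. So invariant curvature tensors have constant curvature, contrary to (\ref{eq:standing}). For $\spin(7)$ on $\R^8\oplus\R$, the other components of $R$ are an invariant $3$-tensor and an invariant quadratic form on $\R^8$. The first vanishes because $-\id\in Spin(7)$, and the second is scalar. So $R$ is $\so(8)$-invariant, which contradicts $\s_0'=\spin(7)$.

For $\su(m)$ with $m\geq3$, $\Lambda^2$ is the sum of $\R$, $\su(m)$ and the real module underlying $\Lambda^{2,0}$. If $m\neq4$ these are irreducible and inequivalent, so $S^2\Lambda^2$ has three invariants, one of which is a $4$-form. If $m=4$ the last module is twice $\R^6$, so there are five invariants, three of which are $4$-forms. In both cases $R=f\pi_1+h\pi_2$, where $\pi_1$ and $\pi_1+\pi_2$ are the curvature tensors of the sphere and of $\CC P^m$. The constant $h$ is not zero. Our frame defines a local almost Hermitian structure. By a theorem of Tricerri and Vanhecke (\cite{tv}, Theorem 12.7), a connected almost Hermitian manifold of dimension at least $6$ with $R=f\pi_1+h\pi_2$ and $h\not\equiv0$ is a complex space form. This contradicts $\nabla R\neq0$.

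For $\fsp(2)\oplus\fsp(1)$ we have $k=5$, so $w(\s_1')\geq3$ by (\ref{eq:weight}). Then $\s_1'$ has rank $3$ or equals $\fsp(2)$. In both cases the group it generates contains $-\id$. Since $\nabla R$ has five arguments, it vanishes, a contradiction.

\subsection{Orthogonal blocks}

In cases (b) and (c), $R$ is invariant under $SO(U)$ for a subspace $U$ of dimension at least $3$. It is then invariant under $O(U)$. Indeed, its part that changes sign under reflections is a combination of tensors having the volume form of $U$ as a factor. Such tensors are alternating in three arguments, hence orthogonal to all curvature tensors.

Let the indices $a,b$ refer to $U$, and $i,j$ to $U^\perp$. After a constant change of frame, $R$ is diagonal:
\begin{equation*}
\Omega_{IJ}=r_{IJ}\,\theta^I\theta^J,\qquad r_{ab}=c,\qquad r_{ia}=c+s_i .
\end{equation*}
The second Bianchi identity reads, for $I\neq J$,
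\begin{equation}
\label{eq:bianchi}
\sum_{L\neq I,J}(r_{LJ}-r_{IJ})\,\omega_{IL}\theta^L\theta^J=\sum_{L\neq I,J}(r_{LI}-r_{IJ})\,\omega_{JL}\theta^L\theta^I .
\end{equation}
Put $\psi_a=\sum_is_i\omega_{ia}\theta^i$. For the pair $(a,b)$, equation (\ref{eq:bianchi}) says $\psi_a\theta^b=\psi_b\theta^a$. So $\psi_a\theta^a\theta^b=0$ for all $b$. As $\dim U\geq3$, this gives $\psi_a=\chi_a\theta^a$, where $\chi_a$ is a combination of the $\theta^i$. Then $\chi_a=-\chi_b$ for $a\neq b$, so all the $\chi_a$ vanish:
\begin{equation}
\label{eq:psi}
\sum_is_i\,\omega_{ia}\theta^i=0 .
\end{equation}

\subsubsection{Case (b)}

All the $s_i$ are equal to some $s$, and all the $r_{ij}$ are equal. Since the curvature is not constant, we may assume $s\neq0$, exchanging the two blocks if necessary. Thus $\sum_i\omega_{ia}\theta^i=0$. Equation (\ref{eq:bianchi}) for $(i,a)$ becomes $(\sum_b\omega_{ib}\theta^b)\,\theta^a=0$. This holds for at least three values of $a$, so $\sum_b\omega_{ib}\theta^b=0$. By Cartan's lemma, $\omega_{ia}$ is a combination of the $\theta^j$ and also a combination of the $\theta^b$. Hence $\omega_{ia}=0$ and $\nabla R=0$, a contradiction.

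\subsubsection{Case (c)}

Here $i,j\in\{1,2\}$ and $a,b\geq3$. Write $r_{12}=c+s_1+s_2+\beta$. Since $R$ is not $\so(n-1)$-invariant, $(s_i,\beta)\neq(0,0)$ for each $i$. The algebra $\s_0$ is $\so(U)$ if $s_1\neq s_2$, and $\so(2)\oplus\so(U)$ otherwise. So the coefficients of
\begin{equation*}
\omega_{ia}=\sum_bB^i_{ab}\theta^b+\sum_jC^a_{ij}\theta^j
\end{equation*}
are constant.

\paragraph*{The Bianchi identity.}
Equation (\ref{eq:psi}) gives $s_iB^i=0$ and $s_1C^a_{12}=s_2C^a_{21}$. Equation (\ref{eq:bianchi}) for $(1,a)$ is then
\begin{equation*}
\Big((s_2-s_1)\,\omega_{12}\theta^2-s_1\sum_b\omega_{1b}\theta^b\Big)\theta^a=\beta\sum_bB^2_{ab}\,\theta^1\theta^2\theta^b .
\end{equation*}
As this holds for at least three values of $a$, the $2$-form in parentheses is a multiple of $\theta^1\theta^2$. The multiple is $(s_2-s_1)\omega_{12}(e_1)$. Together with the equation for $(2,a)$, we obtain
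\begin{equation}
\label{eq:relations}
B^i=\lambda_i\id,\qquad s_iC^a_{ii}=0,\qquad(s_1-s_2)\,\omega_{12}(e_a)=s_1C^a_{12}=s_2C^a_{21},
\end{equation}
where $\lambda_i=0$ if $s_i\neq0$ or if $s_1=s_2$. The coefficient of $\theta^1\theta^2\theta^a$ in (\ref{eq:bianchi}) for $(1,2)$ gives $\beta\tr C^a=0$. If $\beta=0$, both $s_i$ are non-zero and $C^a_{ii}=0$. So $\tr C^a=0$ in all cases.

\paragraph*{A normal form.}
If $(s_1,s_2)\neq(0,0)$, these relations show that the matrices $C^a$ have zero diagonal and are all proportional.

Suppose that $s_1=s_2=0$. Then $B^i=0$, so $U$ is tangent to a totally geodesic foliation. Put $C^u=\sum u_aC^a$ for $u\in U$. Along a geodesic of a leaf, with velocity $u$, we have the Riccati equation $\nabla_uC^u+(C^u)^2+c|u|^2\id=0$. Its trace gives $\det C^u=c|u|^2$. The determinant is an indefinite quadratic form on the $3$-dimensional space $\mathfrak{sl}_2(\R)$, and $\dim U\geq3$. Hence $c=0$, and the $C^u$ are multiples of one nilpotent matrix.

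In both cases, a constant change of frame preserving $R$ yields
\begin{equation*}
\omega_{1a}=\lambda_1\theta^a+\kappa_1\delta_{a3}\theta^2,\qquad\omega_{2a}=\lambda_2\theta^a+\kappa_2\delta_{a3}\theta^1,\qquad s_1\kappa_1=s_2\kappa_2,
\end{equation*}
with $\kappa_1=0$ if $s_1=s_2$. If $\kappa_1=\kappa_2=0$, then $\overline\omega_0$ is $\so(U)$-invariant by (\ref{eq:relations}), contrary to (\ref{eq:standing}). So we may assume $\kappa_2\neq0$. Then $\s_1=\so(U')$, where $U'=\Span(e_4,\ldots,e_n)$. In particular the forms $\omega_{3a}$ have constant coefficients.

\paragraph*{The case $\kappa_1\neq0$.}
Then $s_1,s_2$ are distinct and non-zero, and $\lambda_1=\lambda_2=0$. For $a\geq4$ we have $\Omega_{1a}=\kappa_1\theta^2\omega_{3a}$ and $\Omega_{2a}=\kappa_2\theta^1\omega_{3a}$. These forms are multiples of $\theta^1\theta^a$ and $\theta^2\theta^a$ respectively. So they vanish, and $\omega_{3a}=0$. The only remaining components of $\overline\omega_1$ are $\omega_{12},\omega_{13},\omega_{23}$, and they vanish on $U'$. Thus $\s_2=\s_1$, a contradiction.

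\paragraph*{The case $\kappa_1=0$.}
Then $s_2=0$, hence $\lambda_1=0$. Dropping indices, we have $\omega_{1a}=0$ and $\omega_{2a}=\lambda\theta^a+\kappa\delta_{a3}\theta^1$. The equation $\Omega_{2a}=c\,\theta^2\theta^a$ becomes
\begin{equation*}
\lambda\,\omega_{2a}\theta^2+\kappa\delta_{a3}\,\dd\theta^1+\kappa\,\theta^1\omega_{3a}=c\,\theta^2\theta^a .
\end{equation*}
For $a\geq4$ it gives $c=-\lambda^2$ and $\omega_{3a}=\mu_a\theta^1$, with $\mu_a$ constant. For $a=3$ it gives $\dd\theta^1=-\lambda\theta^1\theta^2$. The equation $\Omega_{3a}=c\,\theta^3\theta^a$ now reads
\begin{equation*}
\theta^1\Big(\lambda\mu_a\theta^2+\lambda\kappa\,\theta^a-\sum_{b\geq4}\mu_b\omega_{ba}\Big)=0\qquad(a\geq4).
\end{equation*}
Multiplying by $\mu_a$ and summing, we get $\lambda\mu_a=0$ for all $a$. If $\lambda\neq0$, all the $\mu_a$ vanish and the equation gives $\lambda\kappa=0$, which is absurd. So $\lambda=c=0$ and $\dd\theta^1=0$.

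Finally, $\Omega_{1a}=\kappa\delta_{a3}\,\omega_{12}\theta^1$ must equal $s_1\theta^1\theta^a$. Hence $s_1=0$ and $\omega_{12}\theta^1=0$. Also $\omega_{12}\theta^2=-\dd\theta^1=0$. So $\omega_{12}=0$, $\Omega_{12}=0$, and $M$ is flat, a contradiction.

\subsection{The remaining algebras in dimension five}

In case (d), the center of $\s_0$ centralizes $\s_0'$. So either $\s_0=\s_0'$ has dimension $3$, or $\s_0=\mathfrak u(2)$ acts on $\CC^2\oplus\R$.

\subsubsection{The three-dimensional stabilizers}

Here $\dim\s_1=1$ and $\s_2=0$, so $E_2$ is a line. A non-zero element of $E_3$ is symmetric and has all its contractions in this line. It is therefore of the form $\xi^{\otimes3}\otimes\rho$ with $\xi\in V^*$, and then $\xi\otimes\rho\in E_1$. The group $\exp\s_1$ acts transitively on the lines of the plane $E_1\simeq\s_0/\s_1$. So all the elements of $E_1\subset V^*\otimes E_0$ are decomposable, and they have a common factor.

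Suppose that $E_1=\Span(\xi_1,\xi_2)\otimes\rho$. The second Bianchi identity gives $\xi_1\wedge\rho=\xi_2\wedge\rho=0$, so $\rho$ is a non-zero multiple of $(\xi_1\wedge\xi_2)^{\otimes2}$. This is impossible, because the elements of $E_0=\so(5)\cdot R$ have zero scalar curvature.

Hence $A\cdot\nabla R=\xi\otimes f(A)$ for $A\in\s_0$, where $f:\s_0\to E_0$ has rank $2$. Expanding $[A,B]\cdot\nabla R$ and projecting the first factor on $\xi^\perp$, we get
\begin{equation*}
(A\cdot\xi)\otimes f(B)=(B\cdot\xi)\otimes f(A).
\end{equation*}
For generic $A,B$, the tensors $f(A),f(B)$ are independent. So $\s_0$ fixes $\xi$. Thus $\s_0=\su(2)$, and the $\s_1$-module $E_1$ embeds in $E_0\simeq\CC^2\oplus\R^3$, where $\R^3$ is trivial. But the weights of $\s_1$ are $\pm2$ on $E_1$ and $0,\pm1$ on $E_0$, a contradiction.

\subsubsection{The unitary stabilizer}

Write $V=H\oplus\R\eta$, with $H=\CC^2$ and $|\eta|=1$. Decompose $\Lambda^2H=\Lambda^+\oplus\Lambda^-$, with an orthonormal basis $\phi_1,\phi_2,\phi_3$ of $\Lambda^+$ such that $\s_0=\Lambda^-\oplus\R\phi_1$. By invariance and the first Bianchi identity, $R$ is the sum of a tensor of constant curvature and of
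\begin{equation*}
S=a\pr_{\Lambda^-}+(a-b)\pr_{\Lambda^+}+3b\,\phi_1\otimes\phi_1 .
\end{equation*}
Here $b\neq0$, since $R$ is not $\so(4)$-invariant. Let $\overline\nabla$ be the connection induced on $H$. Put $hY=\nabla_Y\eta$ for $Y\in H$, and $\overline\nabla\phi_1=\alpha_2\otimes\phi_2+\alpha_3\otimes\phi_3$. We use three components of the second Bianchi identity for $S$. Below, $X,Y,Z\in H$.

\begin{enumerate}
\item The cyclic sum over $(\eta,Y,Z)$, paired with $\eta\wedge X$, gives $S(Y,Z,\nabla_\eta\eta,X)=0$. The nullity space of $S$ in $H$ is a proper invariant subspace, so $\nabla_\eta\eta=0$.
\item The cyclic sum over $(X,Y,Z)$, paired with $\phi_2$ and $\phi_3$, gives $\alpha_2\wedge\phi_1=\alpha_3\wedge\phi_1=0$ on $H$. So $\alpha_2$ and $\alpha_3$ vanish on $H$.
\item The cyclic sum over $(\eta,Y,Z)$, projected on $\Lambda^2H$, gives
\begin{equation*}
(\overline\nabla_\eta S)(Y\wedge Z)+S(hY\wedge Z+Y\wedge hZ)=0 .
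\end{equation*}
The trace-free symmetric part $h_0$ of $h$ acts on $\Lambda^2H$ by a symmetric operator exchanging $\Lambda^+$ and $\Lambda^-$. The other parts of $h$ preserve both spaces, and so do $S$ and $\overline\nabla_\eta S$. Hence $S\circ h_0=0$. Since $S$ is invertible on at least one of $\Lambda^\pm$, we get $h_0=0$.
\end{enumerate}

Identify $E_0\simeq\so(5)/\s_0$ with $H\oplus\Span(\phi_2,\phi_3)$. Then $\nabla R$ is identified with $\overline\omega_0=(h,\eta\otimes z)$, where $h\in\R\id\oplus\,\so(H)$ and $z\in\Span(\phi_2,\phi_3)$. So
\begin{equation*}
E_1\subset\so(H)\oplus\big(\eta\otimes(\s_0\cdot z)\big).
\end{equation*}
The $H$-component of an element of $E_2$ is thus a trilinear form on $H$ which is symmetric in its first two arguments and skew in the last two. It vanishes, and $E_2\subset\eta\otimes\eta\otimes(\s_0\cdot z)$. Now $\s_1$ fixes $z$, and $\s_0$ acts on $\Span(\phi_2,\phi_3)$ through an abelian quotient. So $\s_1$ acts trivially on $E_2$. For $B\in\s_1$ this means $B\cdot B\cdot\nabla^2R=0$, hence $B\in\s_2$. This last contradiction proves that $k_{0,n}\leq n-3$ for $n\geq5$.

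\subsection{Dimension four}

Let $M^4$ be $2$-curvature homogeneous. Then so is $M\times\R$, which is therefore locally homogeneous. Fix $k$, and let $N$ be the space of tangent vectors to $M\times\R$ whose insertion in any argument of $R,\ldots,\nabla^kR$ gives zero. It contains the unit vector of the factor $\R$. A linear isometry between two tangent spaces which preserves these tensors can be composed with an element of $O(N)$ so as to preserve this vector too. So $M$ is $k$-curvature homogeneous for every $k$, and hence locally homogeneous. Thus $k_{0,4}\leq2$.

\section{Examples and sharpness}
\label{s:examples}

\subsection{Metrics built from a Frenet curve}

\begin{prop}
Let $n\geq4$. In every signature there is an analytic $(n-4)$-curvature homogeneous metric on $\R^n$ whose Levi-Civita connection is not locally homogeneous. In Riemannian signature it is complete.
\end{prop}

This gives the last assertion of Theorem \ref{thm:linear}, and the lower bound of Theorem \ref{thm:riemannian} for $n\geq5$. When the function $\kappa$ below is constant, one gets left-invariant metrics on solvable groups, close to the homogeneous examples of \cite{meusers} and \cite{dov}. Rotating a frame along one coordinate is a known way of producing $0$-curvature homogeneous metrics (see \cite{ktv}).

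\begin{proof}
Let $m=n-1$. Give $\R^m$ a scalar product of any signature, with orthonormal basis $(e_i)$. Let $\kappa$ be a positive non-constant analytic function on $\R$, and consider the skew-adjoint endomorphism
\begin{equation*}
W(t)=e_1\wedge e_2+\cdots+e_{m-2}\wedge e_{m-1}+\kappa(t)\,e_{m-1}\wedge e_m .
\end{equation*}
Let $L_0$ be the orthogonal projection on $\R e_1$. Define $Q$, $L$, $F$ by
\begin{equation*}
Q'=QW,\qquad L=QL_0Q^{-1},\qquad F'=LF,\qquad Q(0)=F(0)=\id .
\end{equation*}
The metric is $g=\epsilon\,\dd t^2+\langle F\dd x,F\dd x\rangle$ on $\R\times\R^m$, with $\epsilon=\pm1$. In the Riemannian case it is complete, since it is comparable to the Euclidean metric on each region $|t|\leq T$. Identify $v\in\R^m$ with the vector field $F(t)^{-1}v$. Then $[\partial_t,v]=-Lv$, and the Levi-Civita connection is
\begin{equation*}
\nabla_{\partial_t}\partial_t=\nabla_{\partial_t}v=0,\qquad\nabla_v\partial_t=Lv,\qquad\nabla_uv=-\epsilon\langle Lu,v\rangle\partial_t .
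\end{equation*}

It follows that $\nabla^jR$ is a polynomial in $L,\ldots,L^{(j+1)}$, equivariant under the orthogonal group of $\R^m$. We have $L^{(i)}=QL_iQ^{-1}$, where $L_{i+1}=L_i'+[W,L_i]$. By induction, for $i\leq m-2$ the matrix $L_i$ is constant and involves only $e_1,\ldots,e_{i+1}$. Indeed, for $i\leq m-3$ such a matrix commutes with $e_{m-1}\wedge e_m$. So $\nabla^jR$ has constant components in the frame $(\partial_t,Qe_1,\ldots,Qe_m)$ for $j\leq m-3=n-4$.

Let $(\dd t,\theta^1,\ldots,\theta^m)$ be the dual coframe. Put $\kappa_i=1$ for $i\leq m-2$, $\kappa_{m-1}=\kappa$ and $\kappa_m=0$. With fixed signs depending on the signature,
\begin{gather*}
\nabla\dd t=\pm\theta^1\otimes\theta^1,\qquad\nabla\theta^1=-\theta^1\otimes\dd t\pm\dd t\otimes\theta^2,\\
\nabla\theta^i=\dd t\otimes(\pm\kappa_{i-1}\theta^{i-1}\pm\kappa_i\theta^{i+1})\qquad(i\geq2).
\end{gather*}
Since $L$ has rank one, $R(u,v)=0$ for $u,v\in\R^m$. Moreover $R(\partial_t,v)\partial_t=(L'+L^2)v$, and $L'+L^2$ has rank two. So the multiples of $\dd t$ are the only $1$-forms $\xi$ with $\xi\wedge R=0$.

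Let $\varphi$ be a local affine transformation with connected domain. By the above, $\varphi^*\dd t=f\,\dd t$ for some function $f$. The first equation shows that $f$ is constant and that $\varphi^*\theta^1=b\,\theta^1$ with $b^2=f$. The second then gives $f=1$ and $\varphi^*\theta^2=b\,\theta^2$. The next ones give $\varphi^*\theta^i=b\,\theta^i$ for $i<m$, and $\varphi^*(\kappa\theta^m)=b\,\kappa\theta^m$. Differentiating $\kappa\theta^m$ once more yields $\kappa^2\circ\varphi=\kappa^2$. As $\kappa$ is not constant, the connection is not locally homogeneous.
\end{proof}

\subsection{A four-dimensional example}
\label{ss:four}

On $\R^4$ with coordinates $(t,r,y,z)$, consider the Riemannian metric with orthonormal coframe
\begin{align*}
\theta^1&=\e^r\dd t,&\theta^3&=\e^{-r}\big(\dd y+\tfrac12(y^2-z^2-\e^{2r})\,\dd t\big),\\
\theta^2&=\dd r+y\,\dd t,&\theta^4&=\e^{-r}(\dd z+yz\,\dd t).
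\end{align*}
With $\mu=-z\e^{-r}$, differentiation gives
\begin{align*}
\dd\theta^1&=-\theta^1\theta^2,&\dd\theta^3&=(\theta^1+\theta^3)\theta^2-\mu\,\theta^1\theta^4,\\
\dd\theta^2&=-\theta^1\theta^3,&\dd\theta^4&=\theta^4\theta^2+\mu\,\theta^1\theta^3 .
\end{align*}
The connection forms are therefore
\begin{equation*}
\omega_{12}=\theta^1,\quad\omega_{13}=\omega_{14}=0,\quad\omega_{23}=\theta^1+\theta^3,\quad\omega_{24}=\theta^4,\quad\omega_{34}=\mu\,\theta^1=-z\,\dd t .
\end{equation*}
Using $\dd\omega_{34}=\theta^1\theta^4$, we find $\Omega_{IJ}=r_{IJ}\theta^I\theta^J$ with
\begin{equation*}
r_{13}=r_{14}=1,\qquad r_{12}=r_{23}=r_{24}=r_{34}=-1 .
\end{equation*}
So $R$ has constant components and is invariant under the rotations of the plane $(e_3,e_4)$. All the connection forms except $\omega_{34}$ have constant coefficients. Hence $\nabla R$ has constant components too, and the metric is $1$-curvature homogeneous.

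The Ricci eigenvalues are $1,-3,-1,-1$. A local isometry thus preserves $e_1$ and $e_2$ up to sign. Since $\nabla_{e_1}e_2=e_1-e_3$, it also preserves $e_3$ and $e_4$ up to sign. It must then preserve the non-constant function $\mu^2$. The metric is not locally homogeneous, so $k_{0,4}\geq2$. This ends the proof of Theorem \ref{thm:riemannian}.

\subsection{Killing generators of high order}

We prove the last assertion of Theorem \ref{thm:killing}, using a metric of generalized plane wave type, as in \cite{gn1}. Let $m=n-4\geq1$, and give $\R^m$ a scalar product of signature $(p-2,q-2)$. Put $a(t)=(\e^{t},\ldots,\e^{mt})$ and $b(t)=a(-t)$. In coordinates $(t,s,\bar t,\bar s,y)\in\R^4\times\R^m$, let
\begin{gather*}
g=2\,\dd t\,\dd\bar t+2\,\dd s\,\dd\bar s+\langle\dd y,\dd y\rangle+H(y),\\
H(y)=\langle y,a\rangle\,\dd s^2+\langle y,sb-\tfrac16s^2a''\rangle\,\dd t^2 .
\end{gather*}
For $z=z_0+tz_1+sz_2$ with $z_i\in\R^m$, and functions $f_1,f_2$ of $(t,s)$, the vector field
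\begin{equation*}
Z=z\cdot\partial_y+(f_1-\langle z_1,y\rangle)\,\partial_{\bar t}+(f_2-\langle z_2,y\rangle)\,\partial_{\bar s}
\end{equation*}
satisfies $\cL_Zg=H(z)+2\,\dd t\,\dd f_1+2\,\dd s\,\dd f_2$. By Saint-Venant's compatibility condition, a symmetric tensor $h$ on the $(t,s)$-plane is of the form $2\,\dd t\,\dd f_1+2\,\dd s\,\dd f_2$ if and only if $\partial_t^2h_{ss}-2\partial_t\partial_sh_{ts}+\partial_s^2h_{tt}$ vanishes. For $h=H(z)$ this expression equals
\begin{equation*}
\rho(t)=\tfrac23\langle z_0+tz_1,a''\rangle+2\langle z_1,a'\rangle+2\langle z_2,b\rangle .
\end{equation*}
So, for any $\Phi$ with $\Phi''=\rho$, we can arrange that $\cL_Zg=\Phi(t)\,\dd s^2$.

As $z$ varies, $\rho$ runs over the span of the functions $\e^{jt}$, $t\e^{jt}$, $\e^{-jt}$ with $1\leq j\leq m$. This is the solution space of a linear differential equation of order $3m$ with constant coefficients. Given a point $x$, we can therefore choose $\Phi$ vanishing at $t(x)$ to order exactly $3m+1$.

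The tensor $\cL_Z\nabla^jR$ is the linearization of $\nabla^jR$ in the direction $\cL_Zg$, and this linearization is an operator of order $j+2$. So it vanishes at $x$ for $j\leq3m-2$. For $j=3m-1$, its component on $(\partial_t,\ldots,\partial_t;\partial_t,\partial_s,\partial_s,\partial_t)$ at $x$ is $-\frac12\Phi^{(3m+1)}\neq0$. Thus the $1$-jet of $Z$ at $x$ is a Killing generator of order $3m-1=3n-13$ which is not of order $3m$. It does not come from a Killing field, and $x$ was arbitrary.

\subsection{Models for which the dimension of the structure group is needed}
\label{ss:jets}

Fix $d\geq1$. Let $\g$ have the basis $X,Z,Y_0,\ldots,Y_d$, the only non-zero brackets being $[Y_i,X]=Y_{i-1}$ for $i\geq1$. Let $G$ be simply connected, and let $P\simeq\R^d$ have Lie algebra $\Span(Y_1,\ldots,Y_d)$. The model $G/P$ is effective and has dimension $3$.

On $\hat M=\R^{d+3}$, with coordinates $(x,z,y_0,\ldots,y_d)$, let $P$ act by translating $y_1,\ldots,y_d$. With $\Phi(x)=x^{d+2}$, the fields
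\begin{equation*}
\tilde Y_i=\partial_{y_i},\qquad\tilde X=\partial_x+\sum_{i<d}y_{i+1}\partial_{y_i},\qquad\tilde Z=\e^{\Phi(x)-y_0}\partial_z
\end{equation*}
define a Cartan connection. Put $u_i=y_i-\Phi^{(i)}(x)$. The only non-constant component of the curvature is $K(X,Z)=u_1Z$, and $\tilde Xu_i=u_{i+1}$ for $i<d$. So $\cD^{d-1}K$ is a function of $(u_1,\ldots,u_d)$, and its image is one $P$-orbit. However, $\tilde X^du_1=-\Phi^{(d+1)}(x)$ is a non-constant function on $M$ preserved by local automorphisms. The geometry is thus $(\dim P-1)$-infinitesimally homogeneous and not locally homogeneous.

\section{Appendix: chains of compact semisimple algebras}

\begin{proof}[Proof of Lemma \ref{lem:weight}]
If $\fa=\fa_1\oplus\fa_2$, then $\fb$ is isomorphic to the sum of $\fb\cap\fa_1$ and of its projection on $\fa_2$. Both are semisimple, and at least one is proper. By induction we may assume that $\fa$ is simple, of rank $\ell$, and that $\fb\neq0$.

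Suppose that $\rk\fb<\ell$. Then $w(\fb)\leq2\ell-2-\epsilon(\fb)$. The conclusion can fail only if $\fa$ is of type $A_\ell$ or $D_\ell$ and $\fb$ is a sum of $m$ copies of $F_4$, with $\ell=4m+1$. But then $\fa$ has a faithful representation of dimension at most $8m+2$, whereas a faithful representation of $\fb$ has dimension at least $26m$.

Suppose that $\rk\fb=\ell$. We must show that $\epsilon(\fb)>\epsilon(\fa)$, and we use the classification of subalgebras of maximal rank (\cite{bds}). In type $A_\ell$ there is no such $\fb$. In type $D_\ell$, $\fb$ is a sum of at least two algebras $\so(2m)$ with $m\geq2$, so $\epsilon(\fb)\geq4$. In the other types $\epsilon(\fa)\leq1$. No irreducible root system contains $F_4$ properly, so each simple factor of $\fb$ has $\epsilon\geq1$. This settles the cases where $\fa$ is of type $F_4$ or $\fb$ is not simple. The remaining pairs are $D_\ell\subset B_\ell$, $A_2\subset G_2$, $A_7\subset E_7$, $A_8\subset E_8$ and $D_8\subset E_8$. In all of them $\epsilon(\fb)=2$.
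\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:list}]
Let $d_1,\ldots,d_r\geq3$ be the dimensions of the non-trivial irreducible summands of $\R^n$. Then $\fa\subset\bigoplus\so(d_i)$, and Lemma \ref{lem:weight} gives
\begin{equation*}
n-4\leq w(\fa)\leq\sum(d_i-2)\leq n-2r .
\end{equation*}
If $r\geq2$, equality holds throughout and we are in case (b). Otherwise $\fa$ has a faithful irreducible real representation of dimension $d$, with $d\leq n\leq w(\fa)+4$. If $\fa=\so(d)$, then $d\geq n-2$ and we are in case (b) or (c). Assume from now on that $\fa\neq\so(d)$.

Suppose that $\fa$ is simple. We compare the bound on $d$ with the dimensions of its smallest real representations.
\begin{itemize}
\item For $A_1$ we get $n=5$ and $d\in\{4,5\}$, which is case (d).
\item For $A_\ell$ with $\ell\geq2$, the bound $2\ell+2$ leaves only $\CC^{\ell+1}$, with $n=d$.
\item For $B_\ell$ with $\ell\geq2$, the bound $2\ell+3$ leaves only the spin representation of $B_3$, with $n\leq9$.
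\item For $G_2$ we get $d=n=7$.
\item For $C_\ell$ with $\ell\geq3$, $D_\ell$ with $\ell\geq4$, $F_4$ and $E_\ell$, nothing is left.
\end{itemize}

Suppose that $\fa$ is not simple. Then the representation is a tensor product over the real numbers, the complex numbers or the quaternions. So $\fa$ lies in one of the following algebras.
\begin{itemize}
\item $\so(a)\oplus\so(b)$, with $a,b\geq3$ and $d=ab$. The bound gives $ab\leq a+b$, which is impossible.
\item $\su(a)\oplus\su(b)$, with $a,b\geq2$ and $d=2ab$. The bound gives $2ab\leq2a+2b-2$, which is impossible.
\item $\fsp(a)\oplus\fsp(b)$, with $a\geq b\geq1$ and $d=4ab$. The bound gives $4ab\leq2a+2b+2$. If $(a,b)=(1,1)$, then $\fa=\so(4)$, which was excluded. The only other solution is $(a,b)=(2,1)$. Equality then holds, so $n=8$ and $\fa=\fsp(2)\oplus\fsp(1)$. \qedhere
\end{itemize}
\end{proof}

\begin{thebibliography}{KTV92}

\bibitem[BdS49]{bds} A.~Borel and J.~de Siebenthal, \textit{Les sous-groupes ferm\'es de rang maximum des groupes de Lie clos}, Comment. Math. Helv. \textbf{23} (1949), 200--221.

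\bibitem[BLS20]{bls} T.~Burness, M.~Liebeck and A.~Shalev, \textit{The length and depth of compact Lie groups}, Math. Z. \textbf{294} (2020).

\bibitem[DOV18]{dov} A.~J.~Di Scala, C.~Olmos and F.~Vittone, \textit{Homogeneous Riemannian manifolds with non-trivial nullity}, arXiv:1802.02642.

\bibitem[DM13]{dunn} C.~Dunn and C.~McDonald, \textit{Singer invariants and strongly curvature homogeneous manifolds of type $(1,3)$}, arXiv:1309.1201.

\bibitem[GN04]{gn1} P.~Gilkey and S.~Nik\v{c}evi\'c, \textit{Complete $k$-curvature homogeneous pseudo-Riemannian manifolds}, arXiv:math/0405024.

\bibitem[GN05]{gn2} P.~Gilkey and S.~Nik\v{c}evi\'c, \textit{Complete $k$-curvature homogeneous pseudo-Riemannian manifolds $0$-modeled on an indecomposible symmetric space}, arXiv:math/0504050.

\bibitem[Gro86]{gromov} M.~Gromov, \textit{Partial differential relations}, Springer, 1986.

\bibitem[Jen15]{jentsch} T.~Jentsch, \textit{An estimate for the Singer invariant via the Jet Isomorphism Theorem}, arXiv:1510.00631.

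\bibitem[KTV92]{ktv} O.~Kowalski, F.~Tricerri and L.~Vanhecke, \textit{Curvature homogeneous Riemannian manifolds}, J. Math. Pures Appl. \textbf{71} (1992).

\bibitem[Mel11]{melnick} K.~Melnick, \textit{A Frobenius theorem for Cartan geometries, with applications}, Enseign. Math. \textbf{57} (2011); arXiv:0812.0624.

\bibitem[Meu02]{meusers} C.~Meusers, \textit{High Singer invariant and equality of curvature}, Bull. Belg. Math. Soc. Simon Stevin \textbf{9} (2002).

\bibitem[MP07]{milson} R.~Milson and N.~Pelavas, \textit{The curvature homogeneity bound for Lorentzian four-manifolds}, arXiv:0711.3851.

\bibitem[Nom60]{nomizu} K.~Nomizu, \textit{On local and global existence of Killing vector fields}, Ann. of Math. \textbf{72} (1960), 105--120.

\bibitem[Pec16]{pecastaing} V.~Pecastaing, \textit{On two theorems about local automorphisms of geometric structures}, Ann. Inst. Fourier \textbf{66} (2016). Numbering refers to the preprint arXiv:1402.5048.

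\bibitem[PS96]{podesta} F.~Podest\`a and A.~Spiro, \textit{Introduzione ai gruppi di trasformazioni}, lecture notes, Ancona, 1996.

\bibitem[SSV92]{ssv1} K.~Sekigawa, H.~Suga and L.~Vanhecke, \textit{Four-dimensional curvature homogeneous spaces}, Comment. Math. Univ. Carolin. \textbf{33} (1992).

\bibitem[SSV95]{ssv2} K.~Sekigawa, H.~Suga and L.~Vanhecke, \textit{Curvature homogeneity for four-dimensional manifolds}, J. Korean Math. Soc. \textbf{32} (1995).

\bibitem[Sin60]{singer} I.~M.~Singer, \textit{Infinitesimally homogeneous spaces}, Comm. Pure Appl. Math. \textbf{13} (1960), 685--697.

\bibitem[TV81]{tv} F.~Tricerri and L.~Vanhecke, \textit{Curvature tensors on almost Hermitian manifolds}, Trans. Amer. Math. Soc. \textbf{267} (1981), 365--398.

\bibitem[Tsu02]{tsukada} K.~Tsukada, \textit{Curvature homogeneous spaces whose curvature tensors have large symmetries}, Comment. Math. Univ. Carolin. \textbf{43} (2002).

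\end{thebibliography}

\end{document}
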